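\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\conv}{\mathrm{conv}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Creating convexity takes logarithmically many points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $A\subseteq\R^n$, let $\conv_k(A)$ be the set of convex combinations of $k$ points of $A$. Johnston showed that, even if $A$ has Gaussian measure close to one, $k$ may need to be of order $\sqrt{\log\log n}$ before $\conv_k(A)$ has a large convex subset. We show that the true order is $\log n$. In one direction, we construct a balanced set $A$ of Gaussian measure at least $1-e^{-\sqrt n}$ such that, for $k\le\frac1{10}\log n-3$, all convex subsets of $\conv_k(A)$ have measure less than $e^{-\sqrt n}$. In the other, if $A$ is any Borel set of measure at least $1-\delta$ and $k\ge C\log n$, then $\conv_k(A)$ has a convex subset of measure at least $1-C\delta$. The second result holds for every log-concave measure. Its proof combines a coupling of Langevin diffusions, a local lemma for martingales, and the recent solution of the Kannan--Lov\'asz--Simonovits conjecture.
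\end{abstract}

\maketitle

\section{Introduction and overview}

\subsection{Background}
Let $\gamma_n$ be the standard Gaussian measure on $\R^n$. For $A\subseteq\R^n$ and an integer $k\ge1$, write
\[
A^{\oplus k}:=\{s_1+\cdots+s_k:s_i\in A\},\qquad
\conv_k(A):=\Big\{\sum_{i=1}^k\lambda_is_i:s_i\in A,\ \lambda_i\ge0,\ \sum_{i=1}^k\lambda_i=1\Big\}.
\]
The set $A$ is called balanced if $\lambda A\subseteq A$ whenever $|\lambda|\le1$. The sets $\conv_k(A)$ increase with $k$, and by Carath\'eodory's theorem they reach the convex hull of $A$ no later than $k=n+1$.

Talagrand \cite{Tal95,Tal10} asked whether far fewer operations suffice when $A$ has large Gaussian measure and one only wants to produce some convex set of large Gaussian measure. For Minkowski sums a bounded number is enough. This was proved by Hua, Song and Tudose \cite{HST}, following work of Song \cite{Song}. In the form given by Mazhar \cite{Maz}, the result says that $A+A+A$ contains a convex set of measure at least $1/2$ whenever $\gamma_n(A)>2/3$.

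Convex combinations, unlike sums, never leave the convex hull of $A$. Johnston discovered that for them no bounded number is enough.

\begin{thm}[Johnston \cite{J}]\label{thm:J}
Let $n\ge1$ and $\varepsilon\in(1/n,1/2]$. There is a balanced set $A\subseteq\R^n$ with $\gamma_n(A)\ge1-C/n$ such that $\conv_k(A)$ has no convex subset of Gaussian measure at least $\varepsilon$ when
\[
1\le k\le c\sqrt{\log\log n-\log\log(1/\varepsilon)}-C.
\]
\end{thm}

This leaves the number of points required somewhere between $\sqrt{\log\log n}$ and $n+1$, and we know of no later work that narrows the gap. The purpose of this article is to close it. Our first result improves the lower bound.

\begin{thm}\label{thm:lower}
Let $n\ge1$ and $\varepsilon\in(0,1/2]$. There is a closed balanced set $A\subseteq\R^n$ with $\gamma_n(A)\ge1-\varepsilon$ such that $\conv_k(A)$ has no convex subset of Gaussian measure at least $\varepsilon$ when
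\begin{equation}\label{eq:range}
1\le k\le\tfrac15\big(\log n-\log\log(1/\varepsilon)\big)-3.
\end{equation}
\end{thm}

The choice $\varepsilon=e^{-\sqrt n}$ allows every $k\le\frac1{10}\log n-3$. It strengthens Theorem \ref{thm:J} simultaneously in the range of $k$, in the size of $A$ and in the size of the excluded convex sets.

Our second result is a matching upper bound, which is not special to the Gaussian measure. By a log-concave measure we always mean a probability measure on $\R^n$ with a log-concave density.

\begin{thm}\label{thm:upper}
There is a universal constant $C$ such that for every $n\ge2$ some integer $k\le C\log n$ has the following property. Let $\nu$ be a log-concave measure on $\R^n$, let $\delta\in(0,1)$, and let $A$ be a Borel set with $\nu(A)\ge1-\delta$. Then $\frac1kA^{\oplus k}$, and hence $\conv_k(A)$, contains a convex set $K$ with $\nu(K)\ge1-C\delta$.
\end{thm}

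Let $k_n(\varepsilon)$ be the least $k$ such that, for every balanced Borel set $A\subseteq\R^n$ with $\gamma_n(A)\ge1-\varepsilon$, the set $\conv_k(A)$ has a convex subset of Gaussian measure at least $\varepsilon$. The question answered in \cite{J} is whether $k_n(\varepsilon)$ is bounded in $n$. Together, the two theorems give its order of growth.

\begin{cor}\label{cor:main}
There are universal constants $c,C>0$ such that, for $n\ge2$ and $e^{-\sqrt n}\le\varepsilon\le c$,
\[
\tfrac1{10}\log n-3<k_n(\varepsilon)\le C\log n.
\]
\end{cor}

Theorem \ref{thm:lower} uses only classical tools. Theorem \ref{thm:upper} uses one recent result, the solution of the Kannan--Lov\'asz--Simonovits (KLS) conjecture in the preprints \cite{BKL,BK}, which we state as Theorem \ref{thm:KLS}. Remark \ref{rem:kappa} records the polylogarithmic bound that our proof gives without it.

\subsection{Overview of our proof}
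We begin with Theorem \ref{thm:lower}, where we keep the strategy of \cite{J}. We look for a statistic of the coordinates of a vector that stays below some threshold on $\conv_k(A)$, but nearly reaches that threshold on every large convex set.

Fix $k\ge1$, let $Z$ be a standard Gaussian variable, and set
\begin{equation}\label{eq:params}
t:=\sqrt k,\qquad f(x):=(|x|-t)_+,\qquad p:=\P(|Z|>t),\qquad w:=\E\big[f(Z)\,\big|\,|Z|>t\big].
\end{equation}
Our statistic is the \emph{truncated overshoot} of $s=(s^1,\ldots,s^n)$, defined by
\[
\Psi(s):=\frac1n\sum_{j=1}^n\big(f(s^j)\wedge w\big),
\]
where $\wedge$ denotes the minimum. The threshold is $pw=\E f(Z)$, and the distance from it is measured by
\[
\eta_k:=\frac{e^{-2k}}{250\,k^{5/2}}.
\]

\begin{prop}\label{prop:small}
For all $n,k\ge1$ there is a closed balanced set $A\subseteq\R^n$ with $\gamma_n(A)\ge1-2e^{-8n\eta_k^2}$ such that $\Psi(s)\le pw-2\eta_k$ for every $s\in(1+\eta_k)\conv_k(A)$.
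\end{prop}

\begin{prop}\label{prop:large}
Every convex set $K\subseteq\R^n$ with $\gamma_n(K)\ge\varepsilon>0$ contains a vector $s$ with
\[
\Psi(s)\ge pw-\sqrt{2\log(1/\varepsilon)/n}.
\]
\end{prop}

The truncation behind Proposition \ref{prop:small} comes from the proof of \cite[Theorem 4.2]{J}. There it is applied at a fixed level and gives a gap of $e^{-Ck^2}$. Moving the level out to $\sqrt k$ makes the gap exponential in $k$. Proposition \ref{prop:large} takes the place of the random permutation argument of \cite{J}, and reduces an error of order $(\log n)^{-1/3}$ to one of order $n^{-1/2}$.

\begin{proof}[Proof of Theorem \ref{thm:lower} assuming Propositions \ref{prop:small} and \ref{prop:large}]
We may suppose that some integer satisfies \eqref{eq:range}, and it suffices to treat the largest such integer $k$. Since $k^5\le22e^k$,
\[
\eta_k^{-2}=62500\,k^5e^{4k}\le e^{5k+15}\le n/\log(1/\varepsilon).
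\]
The set $A$ of Proposition \ref{prop:small} therefore has $\gamma_n(A)\ge1-2\varepsilon^8\ge1-\varepsilon$. By Proposition \ref{prop:large}, a convex set of measure at least $\varepsilon$ contains a vector with $\Psi(s)\ge pw-\sqrt2\,\eta_k$. This vector lies outside $(1+\eta_k)\conv_k(A)$, which contains $\conv_k(A)$ because $A$ is balanced.
\end{proof}

We turn to Theorem \ref{thm:upper}. Most of the work goes into the following Carath\'eodory theorem for a single point.

\begin{thm}\label{thm:bary}
There are universal constants $\delta_0\in(0,1)$ and $C$ such that for every $n\ge2$ some integer $k\le C\log n$ has the following property. If $\mu$ is a log-concave measure on $\R^n$ and $A$ is a Borel set with $\mu(A)\ge1-\delta_0$, then the barycentre of $\mu$ lies in $\frac1kA^{\oplus k}$.
\end{thm}

A separation argument then shows that such barycentres fill a large convex set.

\begin{prop}\label{prop:sep}
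Let $\delta,\delta_0\in(0,1)$, let $\nu$ be a log-concave measure, and let $A$ be a Borel set with $\nu(A)\ge1-\delta$. Let $D$ be the set of barycentres of log-concave measures $\mu$ with $\mu(A)\ge1-\delta_0$. Then $D$ contains a convex set $K$ with $\nu(K)\ge1-6\delta/\delta_0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:upper} assuming Theorem \ref{thm:bary} and Proposition \ref{prop:sep}]
Take $\delta_0$ and $k$ from Theorem \ref{thm:bary}. That theorem says that $D\subseteq\frac1kA^{\oplus k}$, and Proposition \ref{prop:sep} supplies $K\subseteq D$.
\end{proof}

Here is the idea behind Theorem \ref{thm:bary}. Suppose that $\mu$ has mean zero and identity covariance. We want $O(\log n)$ dependent samples from $\mu$ that sum to zero and all lie in $A$. We generate each sample as the endpoint of a stationary Langevin diffusion, and follow its conditional expectation, which is a martingale.

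During the last two units of time, a sum of $C\log n$ independent such martingales has an almost deterministic, nondegenerate diffusion matrix. This is matrix concentration, and it accounts for the logarithm. Three such groups can therefore be driven by correlated noises in such a way that their increments cancel, except for a Gaussian term that we insert on purpose. The contribution of all earlier times is, with high probability, an average of two Gaussian vectors. We take two independent teams of diffusions, and use the Gaussian terms of each team to cancel the early contribution of the other.

It remains to make all the endpoints land in $A$. A union bound would require $\mu(A^c)=O(1/\log n)$. However, any two diffusions in the three coupled groups are only weakly correlated, and a martingale analogue of the Lov\'asz local lemma lets us work with a small constant instead.

\subsection{Further discussion and related work}
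Johnston \cite{J} calls the least $k$ for which $\conv_k(A)$ has a convex subset of measure at least $\frac1{10}\gamma_n(A)$ the effective Carath\'eodory number of $A$. By our theorems, its maximum over Borel sets of measure at least $1-c$ has order $\log n$.

Propositions \ref{prop:small} and \ref{prop:large} are also informative when $k$ is fixed. They give a set $A$ whose complement is exponentially small in $n$, and for which all convex subsets of $(1+\eta_k)\conv_k(A)$ are exponentially small as well. So a dimension-free statement that allows a dilation by $1+\eta$ needs at least $c\log(1/\eta)$ points. We do not know whether this many suffice. We also leave open whether \eqref{eq:range} has the right order when $\log(1/\varepsilon)=n^{1-o(1)}$.

Several ingredients of Theorem \ref{thm:upper} have precedents. The log-concave weights in the proof of Proposition \ref{prop:sep}, and the variational problem that produces them, are adapted from \cite[Sections 3 and 4]{HST}. Related separation arguments appear in \cite{DGLN}, in an argument of Talagrand presented in \cite{HST}, and in \cite{Maz,Erc}. In particular, Mazhar \cite{Maz} uses finitely many exterior points and Blaschke selection, and Ercan \cite{Erc} considers log-concave reference measures. Couplings with constant sum are studied under the name of complete mixability \cite{WW}. Diffusions with degenerate joint covariance underlie the semigroup proofs of Gaussian Brunn--Minkowski inequalities \cite{Bor,BH}. Completing a martingale to a Gaussian vector is a device used by Eldan and Lehec \cite{EL}, and Song \cite{Song} brought martingale representations by two Gaussian vectors to Talagrand's problem.

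\subsection{Overview}
The remaining sections prove the four statements assumed above.
\begin{itemize}
\item Section \ref{sec:over} contains the proofs of Propositions \ref{prop:small} and \ref{prop:large}.
\item Section \ref{sec:sep} contains the proof of Proposition \ref{prop:sep}.
\item Section \ref{sec:lang} constructs the two couplings of Langevin diffusions.
\item Section \ref{sec:bary} combines them to prove Theorem \ref{thm:bary}. One elementary lemma is deferred to Appendix \ref{app}.
\end{itemize}
The letters $c,C$ stand for positive universal constants whose values may vary. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\preceq$ for the semidefinite order.

\section{Upper and lower bounds for truncated overshoots}\label{sec:over}

\subsection{Preliminaries}
We use the notation \eqref{eq:params}. For $g:\R\to\R$ write $\mu_s(g):=\frac1n\sum_jg(s^j)$. If $g$ is $1$-Lipschitz, then $s\mapsto\mu_s(g)$ is $n^{-1/2}$-Lipschitz. This applies to $\Psi(s)=\mu_s(f\wedge w)$.

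For $u\ge0$ we have $\P(Z>t+u)\le e^{-tu}\P(Z>t)$, so that $w\le1/t$. Hence
\begin{equation}\label{eq:tw}
t+w\le t+kw\le2\sqrt k.
\end{equation}
Define $\Delta$ by the equation $\E[f(Z)\wedge kw]=pw-k\Delta$. By \eqref{eq:tw},
\[
k\Delta=\E(|Z|-t-kw)_+\ge\frac2{\sqrt{2\pi}}\int_0^{1/\sqrt k}u\,e^{-(2\sqrt k+u)^2/2}\dd u\ge\frac{e^{-2k-5/2}}{\sqrt{2\pi}\,k}\ge\frac{e^{-2k}}{31k}.
\]
In particular,
\begin{equation}\label{eq:Delta}
\Delta\ge8\sqrt k\,\eta_k.
\end{equation}

\subsection{Upper bounds}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Let
\[
A:=\big\{s\in\R^n:\ \mu_s(f)\le pw+\Delta/2,\quad\mu_s(f\wedge kw)\le pw-k\Delta+\Delta/2\big\}.
\]
This set is closed, and it is balanced because $f(x)$ is a nondecreasing function of $|x|$. Each of the two conditions asks that an $n^{-1/2}$-Lipschitz function exceed its Gaussian mean by at most $\Delta/2$. Gaussian concentration and \eqref{eq:Delta} give $\gamma_n(A^c)\le2e^{-n\Delta^2/8}\le2e^{-8n\eta_k^2}$.

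Let $s=\sum_{i=1}^k\lambda_is_i$ be a convex combination of points of $A$, labelled so that $\lambda_1\ge1/k$. Since $f$ is convex and nonnegative, for each coordinate $j$ we have
\[
f(s^j)\wedge w\le\big(\lambda_1f(s_1^j)\big)\wedge w+\sum_{i\ge2}\lambda_if(s_i^j)
\le\lambda_1\big(f(s_1^j)\wedge kw\big)+\sum_{i\ge2}\lambda_if(s_i^j).
\]
Averaging over $j$ gives $\Psi(s)\le pw+\Delta/2-\lambda_1k\Delta\le pw-\Delta/2$.

Finally, $f\wedge w$ is $1$-Lipschitz and is constant on $\{|x|\ge t+w\}$. So \eqref{eq:tw} and \eqref{eq:Delta} give
\[
\Psi((1+\eta_k)s)\le\Psi(s)+2\sqrt k\,\eta_k\le pw-\Delta/4\le pw-2\eta_k.\qedhere
\]
\end{proof}

\subsection{Lower bounds}
Talagrand's transport inequality \cite{Tal96} states that if a probability measure on $\R^n$ has relative entropy $H$ with respect to $\gamma_n$, then it is the law of a vector $G'$ that can be coupled with $G\sim\gamma_n$ so that $\E|G-G'|^2\le2H$.

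\begin{proof}[Proof of Proposition \ref{prop:large}]
Apply this inequality to $\gamma_n$ conditioned on $K$. We obtain $G\sim\gamma_n$ and $G'\in K$ with $\E|G-G'|^2\le2\log(1/\varepsilon)$. Let $\F$ be the finite $\sigma$-field generated by the events $\{G^j>t\}$ and $\{G^j<-t\}$ for $1\le j\le n$, and put
\[
X:=\E[G\mid\F],\qquad X':=\E[G'\mid\F].
\]
Then $X'$ takes values in $K$, because $K$ is convex. Jensen's inequality gives $\E|X-X'|\le\sqrt{2\log(1/\varepsilon)}$.

The coordinates of $G$ are independent, so $X^j=\pm(t+w)$ when $\pm G^j>t$, and $X^j=0$ otherwise. Thus $\E\Psi(X)=pw$. As $\Psi$ is $n^{-1/2}$-Lipschitz, $\E\Psi(X')\ge pw-\sqrt{2\log(1/\varepsilon)/n}$, and some value of $X'$ has the required property.
\end{proof}

\section{Proof of Proposition \ref{prop:sep}}\label{sec:sep}

We first exclude finitely many points of $D^c$ from a large convex set, and then pass to a limit.

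\begin{proof}[Proof of Proposition \ref{prop:sep}]
We may assume that $6\delta<\delta_0$ and $D\ne\R^n$. Let $x_1,x_2,\ldots$ be a dense sequence in $D^c$. Convolving $\nu$ with a narrow Gaussian gives a log-concave measure $\nu'$ with everywhere positive density, such that $|\nu'(S)-\nu(S)|\le\delta$ for all Borel sets $S$.

Fix $J\ge1$. For $\theta=(\theta_1,\ldots,\theta_J)\in(\R^n)^J$ define
\[
H_\theta(y):=\sum_{j=1}^Je^{\langle\theta_j,y-x_j\rangle},\qquad\mathcal E(\theta):=\int\log(1+H_\theta)\dd\nu'.
\]
The function $\mathcal E$ is finite and continuously differentiable, since $\nu'$ has a first moment. For each $j$ we have $\mathcal E(\theta)\ge\int\langle\theta_j,y-x_j\rangle_+\,\nu'(\mathrm dy)$. Because $\nu'$ has full support, the right side is at least a fixed positive multiple of $|\theta_j|$. Hence $\mathcal E$ has a minimiser $\theta$. At this minimiser, the weights
\[
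\pi_j(y):=\frac{e^{\langle\theta_j,y-x_j\rangle}}{1+H_\theta(y)}
\qquad\text{satisfy}\qquad\int(y-x_j)\pi_j(y)\,\nu'(\mathrm dy)=0.
\]
Since $\log(1+H_\theta)$ is convex, each $\pi_j$ is log-concave. The normalisation of $\pi_j\nu'$ is thus a log-concave measure with barycentre $x_j$. As $x_j\notin D$, it gives $A^c$ mass greater than $\delta_0$. Using $\sum_j\pi_j=H_\theta/(1+H_\theta)\le1$, we find
\[
\tfrac12\nu'(H_\theta\ge1)\le\sum_j\int\pi_j\dd\nu'\le\frac1{\delta_0}\sum_j\int_{A^c}\pi_j\dd\nu'\le\frac{2\delta}{\delta_0}.
\]
Choose an open ball $B$, independent of $J$, with $\nu(B^c)\le\delta$. The open convex set $K_J:=B\cap\{H_\theta<1\}$ has $\nu(K_J)\ge1-6\delta/\delta_0$. It contains none of $x_1,\ldots,x_J$, since $H_\theta(x_j)\ge1$.

By Blaschke's selection theorem, a subsequence of the closures of the $K_J$ converges in Hausdorff distance to a compact convex set $K_\infty$. Every neighbourhood of $K_\infty$ contains some $K_J$, so $\nu(K_\infty)\ge1-6\delta/\delta_0$. Let $K$ be the interior of $K_\infty$, which has the same measure.

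For $J\ge j$, the set $K_J$ lies in a closed half-space with $x_j$ on its boundary. By compactness of the unit sphere, the same holds for $K_\infty$, and so $x_j\notin K$. The open set $K$ misses a dense subset of $D^c$, and therefore $K\subseteq D$.
\end{proof}

\section{Couplings of Langevin diffusions}\label{sec:lang}

\subsection{Preliminaries}
A measure is isotropic if it has mean zero and identity covariance. The following theorem was proved by Bizeul, Klartag and Lehec \cite[Theorem 1.1]{BKL}, using a criterion of Song and Zhang. Balasubramanian and Kasiviswanathan \cite{BK} give a proof with $\kappa=25$.

\begin{thm}[KLS conjecture \cite{BKL,BK}]\label{thm:KLS}
There is a universal constant $\kappa\ge1$ such that, for every isotropic log-concave measure $\mu$ on $\R^n$ and every locally Lipschitz $g\in L^2(\mu)$,
\begin{equation}\label{eq:poincare}
\Var_\mu(g)\le\kappa\int|\nabla g|^2\dd\mu.
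\end{equation}
\end{thm}

We also need two facts about independent, bounded, random symmetric $n\times n$ matrices $X_1,\ldots,X_\ell$; see \cite[Lemma 3.4 and Theorem 1.3]{Tropp}. First,
\begin{equation}\label{eq:lieb}
\E\Tr\exp\Big(\sum_iX_i\Big)\le\Tr\exp\Big(\sum_i\log\E e^{X_i}\Big).
\end{equation}
Second, if $\E X_i=0$ and $\|X_i\|\le1$ for all $i$, then for $x\ge0$
\begin{equation}\label{eq:hoeffding}
\P\Big(\Big\|\sum_iX_i\Big\|\ge x\ell\Big)\le2ne^{-x^2\ell/8}.
\end{equation}

Call a log-concave measure \emph{regular} if its density is $e^{-V}$, where $V:\R^n\to\R$ is smooth and each of its derivatives of order at least two is bounded. For the rest of this section, $\mu$ is regular and isotropic, and
\begin{equation}\label{eq:a}
a:=\frac{e^{-4}}{2\kappa},\qquad\alpha:=\frac{a^2}{9600}.
\end{equation}
The Langevin equation
\begin{equation}\label{eq:langevin}
\mathrm dY(s)=-\tfrac12\nabla V(Y(s))\dd s+\mathrm dB(s)
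\end{equation}
has a unique strong solution. We use the following standard properties of its semigroup $(P_t)$; see \cite{BGL} for background. The measure $\mu$ is stationary. The generator $L=\frac12(\Delta-\langle\nabla V,\nabla\rangle)$ is self-adjoint in $L^2(\mu)$, and the quadratic form of $-2L$ is $\int|\nabla g|^2\dd\mu$. If $g$ is smooth and its derivatives of positive order are bounded, then $P_tg(y)$ is $C^{1,2}$ on $[0,\infty)\times\R^n$, its spatial derivatives are bounded on bounded time intervals, and $\partial_tP_tg=LP_tg$. By It\^o's formula,
\begin{equation}\label{eq:ito}
\mathrm d\big(P_{T-s}g(Y(s))\big)=\big\langle\nabla P_{T-s}g(Y(s)),\mathrm dB(s)\big\rangle,\qquad0\le s\le T.
\end{equation}

Let $u_t(y):=\E[Y(t)\mid Y(0)=y]$, let $M_t(y)$ be the Jacobian matrix of $u_t$ at $y$, and put
\[
\Gamma_t(y):=M_t(y)M_t(y)^{\mathsf T},\qquad\bar\Gamma_t:=\int\Gamma_t\dd\mu.
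\]
Applied to the coordinate functions, \eqref{eq:ito} reads $\mathrm d\big(u_{T-s}(Y(s))\big)=M_{T-s}(Y(s))\dd B(s)$.

\begin{lem}\label{lem:Gamma}
For all $t\ge0$ and $y\in\R^n$,
\[
\|M_t(y)\|\le1,\qquad\bar\Gamma_t\preceq e^{-t/\kappa}I,\qquad\int|u_t|^2\dd\mu\le ne^{-t/\kappa}.
\]
Moreover, $\bar\Gamma_t\succeq aI$ for $0\le t\le2$.
\end{lem}

\begin{proof}
Since $V$ is convex, the distance between two solutions of \eqref{eq:langevin} driven by the same Brownian motion is nonincreasing. So $u_t$ is $1$-Lipschitz.

Let $v$ be a unit vector, and let $\rho$ be the spectral measure of the function $\langle v,\cdot\rangle$ for the operator $-2L$. Isotropy gives $\int\rho(\mathrm d\lambda)=\int\lambda\,\rho(\mathrm d\lambda)=1$, and \eqref{eq:poincare} shows that $\rho$ is supported in $[1/\kappa,\infty)$. Now
\[
\int\langle v,u_t\rangle^2\dd\mu=\int e^{-\lambda t}\rho(\mathrm d\lambda),\qquad
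\langle\bar\Gamma_tv,v\rangle=\int|\nabla\langle v,u_t\rangle|^2\dd\mu=\int\lambda e^{-\lambda t}\rho(\mathrm d\lambda).
\]
Both quantities are at most $e^{-t/\kappa}$. By Markov's inequality $\rho([1/\kappa,2])\ge1/2$, so the second is at least $e^{-2t}/(2\kappa)$.
\end{proof}

\subsection{The contribution of early times}
Our first coupling identifies a sum of independent copies of $u_2(Y)$ with an average of two Gaussian vectors.

\begin{prop}\label{prop:early}
Let $N\ge1$, $\sigma\ge\sqrt{12\kappa N}$ and $\eta>0$. On some probability space there are independent vectors $Y_1,\ldots,Y_N$ with law $\mu$, and vectors $G,G'$ each with law $\gamma_n$, such that
\[
\P\Big(\Big|\sum_{i=1}^Nu_2(Y_i)-\frac\sigma2(G+G')\Big|>\eta\Big)\le2ne^{-N}.
\]
\end{prop}

\begin{proof}
Run $N$ independent stationary solutions $Y_i(\cdot)$ of \eqref{eq:langevin} up to a time $T$, and set $Y_i:=Y_i(T)$. Then
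\begin{equation}\label{eq:split}
\sum_iu_2(Y_i)=\sum_iu_{T+2}(Y_i(0))+R(T),\qquad R(s):=\sum_i\int_0^sM_{T+2-r}(Y_i(r))\dd B_i(r).
\end{equation}
By Lemma \ref{lem:Gamma}, we may fix $T$ so large that $|\sum_iu_{T+2}(Y_i(0))|>\eta$ with probability at most $ne^{-N}$.

We now bound the matrix quadratic variation $[R]_T$. Let $H_i(r):=\Gamma_{2+2\kappa r}(Y_i(T-2\kappa r))$ when $0\le2\kappa r\le T$, and $H_i(r):=0$ for all other real $r$. Then
\[
[R]_T=2\kappa\sum_i\int_0^\infty H_i(r)\dd r,\qquad0\preceq H_i(r)\preceq I,\qquad\E H_i(r)\preceq e^{-2r}I.
\]
The matrices $W_i:=\int_0^\infty e^rH_i(r)\dd r$ are independent and bounded, and $\E W_i\preceq I$. For real $z$, the matrix $Q:=\int_z^{z+1}H_i(r)\dd r$ satisfies both $0\preceq Q\preceq I$ and $Q\preceq e^{-z}W_i$. The function $\psi(x):=x/(1+x)$ is operator monotone on $[0,\infty)$, and $x\le2\psi(x)$ on $[0,1]$. Hence $Q\preceq2\psi(Q)\preceq2\psi(e^{-z}W_i)$. Integrating over $z\ge-1$ gives
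\[
\int_0^\infty H_i(r)\dd r\preceq2\int_{-1}^\infty\psi(e^{-z}W_i)\dd z=2X_i,\qquad X_i:=\log(I+eW_i).
\]
Since $\E e^{X_i}\preceq(1+e)I\preceq e^2I$, inequality \eqref{eq:lieb} yields $\E\Tr\exp(\sum_iX_i)\le ne^{2N}$. Therefore
\begin{equation}\label{eq:qv}
\P\big(\|[R]_T\|\ge\sigma^2\big)\le\P\Big(\Big\|\sum_iX_i\Big\|\ge3N\Big)\le ne^{-N}.
\end{equation}

Let $\tau:=T\wedge\inf\{s:\|[R]_s\|\ge\sigma^2\}$. Take $Z\sim\gamma_n$ independent of the diffusions, and define $G$ and $G'$ as the two vectors
\[
\sigma^{-1}\Big(R(\tau)\pm\big(\sigma^2I-[R]_\tau\big)^{1/2}Z\Big).
\]
For $\xi\in\R^n$, the process $\exp\big(\mathrm i\langle\xi,R(s)\rangle+\frac12\langle[R]_s\xi,\xi\rangle\big)$ stopped at $\tau$ is a bounded martingale. Integrating out $Z$ thus shows that $\sigma G$ and $\sigma G'$ have characteristic function $e^{-\sigma^2|\xi|^2/2}$. Finally, $\frac\sigma2(G+G')=R(\tau)$, which equals $R(T)$ outside the event in \eqref{eq:qv}. The claim follows from \eqref{eq:split}.
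\end{proof}

\subsection{A local lemma for martingales}
In the next lemma, $q_i(s)$ should be thought of as the conditional probability at time $s$ of the $i$th of $N$ bad events. Like the Lov\'asz local lemma \cite{ErL}, it gives an exponentially small lower bound for the probability of avoiding all of them.

\begin{lem}\label{lem:local}
Let $q_*,\Lambda>0$, and let $q_1,\ldots,q_N$ be continuous martingales for a filtration $(\F_s)_{1\le s\le2}$, with values in $[q_*,1]$. Suppose that their covariations satisfy $\mathrm d[q_i,q_j]_s=c_{ij}(s)\dd s$, where
\[
|c_{ij}|\le\frac\Lambda N\sqrt{c_{ii}c_{jj}}\qquad\text{for }i\ne j.
\]
Then
\[
\P\big(q_i(2)<1\text{ for all }i\bigm|\F_1\big)\ge\prod_{i=1}^N(1-q_i(1))^3-\exp\Big(-\frac N{36\Lambda^2}\Big).
\]
\end{lem}

\begin{proof}
Let $\phi(q):=1-3q+2q^{3/2}=(1-\sqrt q)^2(1+2\sqrt q)$. On $[0,1]$ we have
\[
(1-q)^3\le\phi(q)\le1-q\le e^{-q},
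\]
the first inequality being the arithmetic-geometric mean inequality $3q^2\le2q^{3/2}+q^3$. For $0<q<1$,
\[
\phi'(q)=-3(1-\sqrt q),\qquad\phi''(q)=\frac3{2\sqrt q},\qquad\frac{\phi'(q)^2}{\phi(q)\phi''(q)}=\frac{6\sqrt q}{1+2\sqrt q}\le6\sqrt q.
\]
Put $F(s):=\prod_i\phi(q_i(s))$ and $\vartheta:=\exp(-N/(36\Lambda^2))$. Let $\tau$ be the first time at which $F\le\vartheta$, with $\tau:=2$ if there is none. Write $\phi_i,\phi_i',\phi_i''$ for the values at $q_i(s)$. Before $\tau$ all the $\phi_i$ are positive and $\sum_iq_i\le\log(1/F)\le N/(36\Lambda^2)$. Consequently
\[
\sum_i\frac{(\phi_i')^2}{\phi_i\phi_i''}\le6\Big(N\sum_iq_i\Big)^{1/2}\le\frac N\Lambda.
\]
By the hypothesis and the Cauchy--Schwarz inequality,
\[
\Big|\sum_{i\ne j}\frac{\phi_i'\phi_j'}{\phi_i\phi_j}c_{ij}\Big|
\le\frac\Lambda N\Big(\sum_i\frac{|\phi_i'|}{\phi_i}\sqrt{c_{ii}}\Big)^2
\le\sum_i\frac{\phi_i''}{\phi_i}c_{ii}.
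\]
The drift of $F$ in It\^o's formula is
\[
\frac F2\Big(\sum_i\frac{\phi_i''}{\phi_i}c_{ii}+\sum_{i\ne j}\frac{\phi_i'\phi_j'}{\phi_i\phi_j}c_{ij}\Big),
\]
which is therefore nonnegative before $\tau$. So $F(s\wedge\tau)$ is a bounded submartingale, and
\[
F(1)\le\E[F(\tau)\mid\F_1]\le\vartheta+\P(F(2)>0\mid\F_1).
\]
Since $\phi(1)=0$ and $\phi(q)\ge(1-q)^3$, this proves the lemma.
\end{proof}

To control the product in Lemma \ref{lem:local} we use a simple reverse hypercontractive estimate. For the link between such estimates and the Poincar\'e inequality, see \cite{MOS}.

\begin{lem}\label{lem:log}
Let $0<\delta\le1/4$, and let $h:\R^n\to[0,1]$ be smooth with bounded derivatives. If $\int h\dd\mu\ge1-\delta$, then $\int\log(1/P_1h)\dd\mu\le20\kappa\delta$.
\end{lem}

\begin{proof}
Replacing $h$ by $\epsilon+(1-\epsilon)h$ and using monotone convergence, we may assume that $h$ is bounded away from zero. Let $g_t:=\log(1/P_th)\ge0$ and $U(t):=\int g_t\dd\mu$. Integration by parts and \eqref{eq:poincare} give
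\[
U'(t)=-\frac12\int|\nabla g_t|^2\dd\mu\le-\frac{\Var_\mu(g_t)}{2\kappa}.
\]
Since $x\wedge1\le2(1-e^{-x})$ for $x\ge0$, we have $\int(g_t\wedge1)\dd\mu\le2\delta$, and in particular $\mu(g_t>1)\le2\delta$. On the set $\{g_t>1\}$ write $g_t=U+(g_t-U)$ and apply Cauchy--Schwarz. This gives
\[
U\le2\delta+2\delta U+\sqrt{2\delta\Var_\mu(g_t)},\qquad\text{so that}\qquad U\le4\delta+\sqrt{8\delta\Var_\mu(g_t)}.
\]
Hence $U'\le-(U-4\delta)_+^2/(16\kappa\delta)$. As long as $U>4\delta$, the function $1/(U-4\delta)$ thus increases at rate at least $1/(16\kappa\delta)$. It follows that $U(1)\le4\delta+16\kappa\delta\le20\kappa\delta$.
\end{proof}

\subsection{Cancellation at late times}
We come to the main coupling.

\begin{prop}\label{prop:late}
Let $N$ be a positive multiple of $3$, and let $A$ be a nonempty Borel set. Let $Y_1,\ldots,Y_N\sim\mu$ and $G\sim\gamma_n$ all be independent, and put
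\begin{equation}\label{eq:X}
X:=\sum_{i=1}^Nu_2(Y_i)+\sqrt{aN/3}\;G.
\end{equation}
Then
\[
\P\big(\dist(X,A^{\oplus N})>e^{-\alpha N}\big)\le\frac{60\kappa}\alpha\,\mu(A^c)+48Nn^2e^{-\alpha N}.
\]
\end{prop}

\begin{proof}
The bound is trivial unless $\mu(A^c)<1/4$ and $\alpha N\ge1$, so we assume both. We may also assume that $A$ is open: for general $A$, apply the result to the open $\epsilon$-neighbourhood of $A$ and let $\epsilon\downarrow0$. Write $N=3\ell$ and divide $\{1,\ldots,N\}$ into three groups of size $\ell$, indexed by $g\in\mathbb Z/3\mathbb Z$. Put
\[
b(s):=\sqrt{a\ell/3}\,(1-s)_+,\qquad\text{so that}\qquad\int_0^19b(s)^2\dd s=a\ell.
\]

\medskip\noindent\emph{Step 1: the covariance of the noise.}
Fix $s\in[0,2]$ and $\mathbf y=(y_1,\ldots,y_N)\in(\R^n)^N$. Let $\mathbf M_g$ be the $n\times n\ell$ matrix whose blocks are the $M_{2-s}(y_i)$ with $i$ in group $g$. Define
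\[
S_g:=\mathbf M_g\mathbf M_g^{\mathsf T}=\sum_{i\text{ in group }g}\Gamma_{2-s}(y_i),\qquad d(s,\mathbf y):=\max_g\|S_g-\ell\bar\Gamma_{2-s}\|.
\]
Suppose first that $d\le a\ell/5$. By Lemma \ref{lem:Gamma}, $S_g\succeq\frac45a\ell I$, and
\[
D_g:=\tfrac12\big(S_g+S_{g+1}-S_{g-1}-b^2I\big)\succeq\tfrac12\big(1-\tfrac35-\tfrac13\big)a\ell I\succeq0.
\]
Take independent standard Gaussian vectors $\zeta,\zeta_g\in\R^n$ and $\zeta_g'\in\R^{n\ell}$, and set
\begin{align*}
\omega_g&:=D_g^{1/2}\zeta_g-D_{g-1}^{1/2}\zeta_{g-1}+b\zeta,\\
\xi_g&:=\mathbf M_g^{\mathsf T}S_g^{-1}\omega_g+\big(I-\mathbf M_g^{\mathsf T}S_g^{-1}\mathbf M_g\big)\zeta_g'.
\end{align*}
The covariance of $\omega_g$ is $D_g+D_{g-1}+b^2I=S_g$, and $\mathbf M_g^{\mathsf T}S_g^{-1}\mathbf M_g$ is an orthogonal projection. So each $\xi_g$ is a standard Gaussian vector in $\R^{n\ell}$. Moreover,
\begin{equation}\label{eq:cancel}
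\sum_g\mathbf M_g\xi_g=\sum_g\omega_g=3b\zeta.
\end{equation}
Let $\Sigma^*(s,\mathbf y)$ be the covariance matrix of $(\xi_1,\xi_2,\xi_3,\zeta)$. It is continuous on the set $\{d\le a\ell/5\}$. For arbitrary $(s,\mathbf y)$ define
\[
\chi:=1\wedge\Big(2-\frac{10d}{a\ell}\Big)_+,\qquad\Sigma:=\chi\Sigma^*+(1-\chi)I,
\]
where the first term is read as zero when $d\ge a\ell/5$. Then $\Sigma$ is bounded, continuous and positive semidefinite. Its four diagonal blocks, which correspond to $\xi_1,\xi_2,\xi_3,\zeta$, are identity matrices.

For $1\le i,j\le N$, let $\Sigma_{ij}$ be the $n\times n$ block belonging to the indices $i$ and $j$. We claim that
\begin{equation}\label{eq:weak}
\|\Sigma_{ij}\|\le\frac5{4a\ell}\le\frac4{aN}\qquad\text{for }i\ne j.
\end{equation}
Within a group the block vanishes. If $i$ and $j$ lie in different groups $g$ and $g'$, and $\chi>0$, the block is $\chi$ times the cross-covariance of $M_{2-s}(y_i)^{\mathsf T}S_g^{-1}\omega_g$ and $M_{2-s}(y_j)^{\mathsf T}S_{g'}^{-1}\omega_{g'}$. Each of these vectors has covariance at most $\frac5{4a\ell}I$, so \eqref{eq:weak} follows from Cauchy--Schwarz.

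\medskip\noindent\emph{Step 2: the coupled diffusions.}
For $\mathbf Y=(Y_1,\ldots,Y_N)$ and $0\le s\le2$, consider the system
\[
\mathrm dY_i(s)=-\tfrac12\nabla V(Y_i(s))\dd s+\mathrm dB_i(s),\qquad
\mathrm d(B_1,\ldots,B_N,\beta)(s)=\Sigma(s,\mathbf Y(s))^{1/2}\dd W(s).
\]
Here $W$ is a standard Brownian motion in $\R^{n(N+1)}$, the processes $B_i$ and $\beta$ start from zero, and $\mathbf Y(0)\sim\mu^{\otimes N}$. The coefficients are continuous and grow at most linearly, so there is a weak solution on some filtered space with filtration $(\F_s)$; see \cite[Chapter 5, Theorem 3.10]{EK}.

By L\'evy's characterisation, $\beta$ is an $(\F_s)$-Brownian motion in $\R^n$, and the $B_i$ in any one group form an $(\F_s)$-Brownian motion in $\R^{n\ell}$. Hence the $Y_i$ in any one group are independent stationary solutions of \eqref{eq:langevin}. By \eqref{eq:hoeffding}, at each time $s$,
\begin{equation}\label{eq:badtime}
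\P\big(\chi(s,\mathbf Y(s))<1\big)\le6ne^{-a^2\ell/800}=6ne^{-4\alpha N}.
\end{equation}
Since $\beta$ is independent of $\F_0$, the vector
\[
X:=\sum_iu_2(Y_i(0))+\int_0^13b(s)\dd\beta(s)
\]
has the law specified in \eqref{eq:X}. It is $\F_1$-measurable.

Let $R:=\sum_iY_i(2)-X$. By \eqref{eq:ito},
\[
R=\sum_i\int_0^2M_{2-s}(Y_i(s))\dd B_i(s)-\int_0^23b(s)\dd\beta(s).
\]
By \eqref{eq:cancel}, the term $\chi\Sigma^*$ contributes nothing to the quadratic variation of this integral. The quadratic variation therefore has density $(1-\chi)(S_1+S_2+S_3+9b^2I)\preceq2N(1-\chi)I$. With \eqref{eq:badtime}, this gives
\begin{equation}\label{eq:R}
\E|R|^2\le24Nn^2e^{-4\alpha N}.
\end{equation}

\medskip\noindent\emph{Step 3: landing in $A$.}
Let $\mu(A^c)<\delta\le1/4$. As $A$ is open, there is a smooth function $h$ with compact support in $A$ such that $0\le h<1$ and $\int h\dd\mu\ge1-\delta$. The martingales $q_i(s):=1-P_{2-s}h(Y_i(s))$ take values in $[1-\max h,1]$. By \eqref{eq:ito}, their covariations have densities
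\[
c_{ij}=\langle v_i,\Sigma_{ij}v_j\rangle,\qquad v_i:=\nabla P_{2-s}h(Y_i(s)).
\]
Since $\Sigma_{ii}=I$, the bound \eqref{eq:weak} allows us to apply Lemma \ref{lem:local} with $\Lambda=4/a$. As $a^2/576\ge4\alpha$, we obtain
\begin{equation}\label{eq:allinA}
\P\big(Y_i(2)\in A\text{ for all }i\bigm|\F_1\big)\ge\Pi-e^{-4\alpha N},\qquad\Pi:=\prod_i\big(P_1h(Y_i(1))\big)^3.
\end{equation}
Each $Y_i(1)$ has law $\mu$, so Lemma \ref{lem:log} gives $\E\log(1/\Pi)\le60\kappa\delta N$. By Markov's inequality,
\begin{equation}\label{eq:Pi}
\P(\Pi<e^{-\alpha N})\le60\kappa\delta/\alpha.
\end{equation}

Consider the event $E:=\{\Pi\ge e^{-\alpha N},\ \dist(X,A^{\oplus N})>e^{-\alpha N}\}$, which belongs to $\F_1$. On $E$, the right side of \eqref{eq:allinA} is at least $\frac12e^{-\alpha N}$. If $E$ occurs and every $Y_i(2)$ lies in $A$, then $|R|>e^{-\alpha N}$. Hence, by \eqref{eq:R},
\[
\tfrac12e^{-\alpha N}\,\P(E)\le\P(|R|>e^{-\alpha N})\le24Nn^2e^{-2\alpha N}.
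\]
Thus $\P(E)\le48Nn^2e^{-\alpha N}$. Adding \eqref{eq:Pi} and letting $\delta\downarrow\mu(A^c)$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:bary}}\label{sec:bary}

The two couplings produce points of $A$ whose sum is very close to zero. The following quantitative form of Steinhaus's theorem removes the error, at the cost of doubling the number of points. It is proved in Appendix \ref{app}.

\begin{lem}\label{lem:stein}
Let $\mu$ be regular and isotropic, let $\delta>0$, and let $A$ be a Borel set with $\mu(A)\ge1-\delta$. There is a closed set $A_0$ with $\mu(A_0)\ge1-8\delta$ such that every point within distance $\delta/(64n^2)$ of $A_0$ lies in $\frac12(A+A)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:bary}]
With $a$ and $\alpha$ as in \eqref{eq:a}, set
\[
m:=\Big\lceil\frac{18\kappa}a\Big\rceil,\qquad\delta_1:=\frac\alpha{3840\,m\kappa},\qquad\delta_0:=\frac{\delta_1}2,\qquad r:=\frac{\delta_1}{64n^2}.
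\]
Let $N$ be the least positive multiple of $3$ for which
\begin{equation}\label{eq:N}
192mNn^2e^{-\alpha N}+4ne^{-2mN}<\tfrac12\qquad\text{and}\qquad e^{-\alpha N}\le r,
\end{equation}
and let $k:=8mN$. Since $\kappa$ is universal, so is $\delta_0$, and $k\le C\log n$.

Suppose first that $\mu$ is regular and $\mu(A)\ge1-\delta_1$. The statement is invariant under invertible affine maps, so we may take $\mu$ to be isotropic. We must then show that $0\in A^{\oplus k}$. Let $A_0$ be the set given by Lemma \ref{lem:stein} with $\delta=\delta_1$.

Put $\sigma:=2m\sqrt{aN/3}$. By the choice of $m$ we have $\sigma^2\ge12\kappa\cdot2mN$. So Proposition \ref{prop:early} applies with $2mN$ vectors and $\eta=e^{-\alpha N}$. Take two independent copies
\[
\big((Y_i)_{i\le2mN},G,G'\big)\qquad\text{and}\qquad\big((\tilde Y_i)_{i\le2mN},\tilde G,\tilde G'\big)
\]
of the resulting coupling. Divide $\{1,\ldots,2mN\}$ into blocks $I_1,\ldots,I_{2m}$ of size $N$. Let $(G_j,\tilde G_j)$ equal $(G,\tilde G)$ for $j\le m$, and $(G',\tilde G')$ for $m<j\le2m$. Now exchange the Gaussian vectors of the two copies, by setting
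\[
X_j:=\sum_{i\in I_j}u_2(Y_i)-\sqrt{aN/3}\;\tilde G_j,\qquad
\tilde X_j:=\sum_{i\in I_j}u_2(\tilde Y_i)-\sqrt{aN/3}\;G_j.
\]
Because the copies are independent, each of these $4m$ vectors has the law of the vector $X$ in \eqref{eq:X}. Their total is
\[
\sum_{j=1}^{2m}(X_j+\tilde X_j)=\Big(\sum_iu_2(Y_i)-\frac\sigma2(G+G')\Big)+\Big(\sum_iu_2(\tilde Y_i)-\frac\sigma2(\tilde G+\tilde G')\Big).
\]
Consider the event that all $4m$ vectors are within distance $e^{-\alpha N}$ of $A_0^{\oplus N}$, and that their total has norm at most $2e^{-\alpha N}$. By Propositions \ref{prop:early} and \ref{prop:late} and by \eqref{eq:N}, this event fails with probability at most
\[
4m\Big(\frac{60\kappa}\alpha\cdot8\delta_1+48Nn^2e^{-\alpha N}\Big)+4ne^{-2mN}<1.
\]
It follows that
\[
\dist\big(0,A_0^{\oplus4mN}\big)\le(4m+2)e^{-\alpha N}<4mNr.
\]
So there are points $y_1,\ldots,y_{4mN}\in A_0$ whose average $\bar y$ satisfies $|\bar y|<r$. The points $y_i-\bar y$ sum to zero, and each of them lies in $\frac12(A+A)$ by Lemma \ref{lem:stein}. Hence $0\in A^{\oplus8mN}$, as required.

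Now let $\mu$ be any log-concave measure with $\mu(A)\ge1-\delta_0$. Condition $\mu$ on a large ball, convolve the result with a centred Gaussian of covariance $\epsilon I$, and translate it so as to restore the barycentre. This gives a log-concave measure $\mu'$. Up to a translation and an additive constant, its potential is $|y|^2/(2\epsilon)-\mathcal L(y/\epsilon)$, where $\mathcal L$ is the logarithmic Laplace transform of a compactly supported measure. Every derivative of $\mathcal L$ of positive order is bounded, so $\mu'$ is regular. If the ball is large and $\epsilon$ is small, then $\mu'$ is within $\delta_0$ of $\mu$ in total variation. Thus $\mu'(A)\ge1-\delta_1$, and the regular case applies to $\mu'$.
\end{proof}

\begin{remark}\label{rem:kappa}
Theorem \ref{thm:KLS} enters only through the value of $\kappa$ in dimension $n$. For any $\kappa\ge1$ for which \eqref{eq:poincare} holds in that dimension, the choices above give $m\le C\kappa^2$ and $N\le C\kappa^2\log(\kappa n)$, so that
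\[
k\le C\kappa^4\log(\kappa n)\qquad\text{and}\qquad\delta_0\ge c\kappa^{-5}.
\]
Klartag's earlier bound $\kappa\le C\log n$ \cite{Kl} therefore already yields Theorem \ref{thm:upper} with $k\le C\log^5n$ and $\nu(K)\ge1-C\delta\log^5n$. In the other direction, the order $\log n$ in Theorem \ref{thm:bary} cannot be lowered, by Proposition \ref{prop:sep} and Theorem \ref{thm:lower}.
\end{remark}

\appendix
\section{Proof of Lemma \ref{lem:stein}}\label{app}

We first bound the effect of a small translation on $\mu$. Bounds of this kind are known (see \cite{EGT} and the references there), and we include a short proof.

\begin{lem}\label{lem:grad}
If $\mu$ is regular and isotropic with density $e^{-V}$, then $\int|\nabla V|\dd\mu\le8n$. Consequently $|\mu(S+v)-\mu(S)|\le8n|v|$ for every Borel set $S$ and every $v\in\R^n$.
\end{lem}

\begin{proof}
Let $Y,Y',Z$ be independent with law $\mu$. Integration by parts gives $\E\nabla V(Y)=0$ and $\E\langle\nabla V(Y),Y\rangle=n$. The function
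\[
\mathcal B(z,y):=V(z)-V(y)-\langle\nabla V(y),z-y\rangle
\]
is nonnegative by convexity, and so $\E|\mathcal B(Z,Y)|=\E\mathcal B(Z,Y)=n$.

An isotropic log-concave density on the line is bounded by $1$ \cite[Lemma 5.5]{LV}. Hence $\E|\langle\theta,Z\rangle-x|\ge|\theta|/4$ for all $\theta\in\R^n$ and $x\in\R$. The function $z\mapsto\mathcal B(z,y')-\mathcal B(z,y)$ is affine with gradient $\nabla V(y)-\nabla V(y')$. Using Jensen's inequality first, we conclude that
\[
\E|\nabla V(Y)|\le\E|\nabla V(Y)-\nabla V(Y')|\le4\,\E|\mathcal B(Z,Y')-\mathcal B(Z,Y)|\le8n.
\]
The second claim follows because $\int|e^{-V(y+v)}-e^{-V(y)}|\dd y\le|v|\int|\nabla V|\dd\mu$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stein}]
Let $\varrho:=\delta/(8n)$, let $U$ be uniformly distributed on the ball $B(0,\varrho)$, and define
\[
A_0:=\{y\in\R^n:\P(y+U\notin A)\le1/4\}.
\]
This set is closed, since the probability is a continuous function of $y$. By Lemma \ref{lem:grad}, $\int\P(y+U\notin A)\,\mu(\mathrm dy)\le\delta+8n\varrho=2\delta$. Markov's inequality gives $\mu(A_0^c)\le8\delta$.

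Let $y\in A_0$ and $|z-y|\le\varrho/(8n)=\delta/(64n^2)$. The ball $B':=B(z,(1-\frac1{8n})\varrho)$ lies inside $B(y,\varrho)$ and has at least $7/8$ of its volume. So $A^c$ occupies a proportion at most $2/7<1/2$ of $B'$. The set $A\cap B'$ must therefore meet its reflection in $z$, which means that $z\in\frac12(A+A)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{BK} K. Balasubramanian and S. Kasiviswanathan, \emph{A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures}, arXiv:2610.07728 (2026).

\bibitem{BH} F. Barthe and N. Huet, \emph{On Gaussian Brunn--Minkowski inequalities}, Studia Math. 191 (2009).

\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec, \emph{Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture}, arXiv:2610.05474 (2026).

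\bibitem{Bor} C. Borell, \emph{The Ehrhard inequality}, C. R. Math. Acad. Sci. Paris 337 (2003).

\bibitem{DGLN} D. Dadush, S. Garg, S. Lovett and A. Nikolov, \emph{Towards a constructive version of Banaszczyk's vector balancing theorem}, Theory Comput. 15 (2019).

\bibitem{EL} R. Eldan and J. Lehec, \emph{Bounding the norm of a log-concave vector via thin-shell estimates}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116, Springer, 2014.

\bibitem{Erc} E. Ercan, \emph{Vector balancing in convex order}, arXiv:2609.38228 (2026).

\bibitem{ErL} P. Erd\H{o}s and L. Lov\'asz, \emph{Problems and results on 3-chromatic hypergraphs and some related questions}, in Infinite and Finite Sets, North-Holland, 1975.

\bibitem{EGT} A. Eskenazis, A. Giannopoulos and N. Tziotziou, \emph{Functional perimeter and the dimensional Brunn--Minkowski inequality for log-concave measures}, arXiv:2605.02747 (2026).

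\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{HST} D. M. Hua, A. Song and S. Tudose, \emph{On Talagrand's convexity conjecture}, arXiv:2605.10908 (2026).

\bibitem{J} S. G. G. Johnston, \emph{On creating convexity in high dimensions}, arXiv:2502.10382 (2025).

\bibitem{Kl} B. Klartag, \emph{Logarithmic bounds for isoperimetry and slices of convex sets}, Ars Inven. Anal. (2023).

\bibitem{LV} L. Lov\'asz and S. Vempala, \emph{The geometry of logconcave functions and sampling algorithms}, Random Structures Algorithms 30 (2007).

\bibitem{Maz} O. Mazhar, \emph{A constructive solution to Talagrand's Gaussian convexification problem}, arXiv:2609.14832 (2026).

\bibitem{MOS} E. Mossel, K. Oleszkiewicz and A. Sen, \emph{On reverse hypercontractivity}, Geom. Funct. Anal. 23 (2013).

\bibitem{Song} A. Song, \emph{Sum of Gaussian vectors and large sets}, arXiv:2602.22342 (2026).

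\bibitem{Tal95} M. Talagrand, \emph{Are all sets of positive measure essentially convex?}, in Geometric Aspects of Functional Analysis, Oper. Theory Adv. Appl. 77, Birkh\"auser, 1995.

\bibitem{Tal96} M. Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. 6 (1996).

\bibitem{Tal10} M. Talagrand, \emph{Are many small sets explicitly small?}, in Proceedings of the 42nd ACM Symposium on Theory of Computing, 2010.

\bibitem{Tropp} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012).

\bibitem{WW} B. Wang and R. Wang, \emph{The complete mixability and convex minimization problems with monotone marginal densities}, J. Multivariate Anal. 102 (2011).

\end{thebibliography}

\end{document}
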